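\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\poly}{poly}

\title{An elementary bound in the girth Ramsey theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given an $n$-vertex graph $F$ and integers $r$ and $\ell$, we construct a graph $G$ in which every $r$-colouring of the edges yields a monochromatic induced copy of $F$, and every $\ell$ vertices induce a subgraph of a forest of copies of $F$. The order of $G$ is at most a tower of height $18$ in a polynomial of $n$, $r$ and $\ell$. In particular, every graph containing a cycle has a Ramsey graph of the same girth whose order is bounded by a tower of absolute constant height.

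The existence of such $G$ is the graph case of the girth Ramsey theorem of Reiher and R\"odl. Their proof, and the recent short proof of the girth statement by Hubi\v{c}ka and Ne\v{s}et\v{r}il, use a number of exponential steps which grows with $F$ and $r$. We replace this iteration by an entropy argument about random colourings of sparse graphs.
\end{abstract}

\section{Introduction}

For graphs $F$ and $G$, write $G\to(F)_r$ if every colouring of $E(G)$ with $r$ colours contains a monochromatic induced copy of $F$. How sparse can such a graph $G$ be locally, and how many vertices does it then need? Ne\v{s}et\v{r}il and R\"odl showed that $G$ can have the same clique number as $F$ \cite{NR76}, and that it can have girth at least five whenever $F$ does \cite{NR87}. R\"odl and Ruci\'nski \cite{RRu}, answering a question of Erd\H{o}s, showed that the girth can be preserved when $F$ is a cycle. The general problem was settled by the \emph{girth Ramsey theorem} of Reiher and R\"odl \cite{RR}: there is always a graph $G\to(F)_r$ which has the same girth as $F$ and, moreover, locally looks like a forest of copies of $F$.

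In this paper we study the order of $G$. With no local restriction it can be exponential in $v(F)$ for fixed $r$, by a theorem of Arag\~ao, Campos, Dahia, Filipe and Marciano \cite{ACDFM}. When $F$ is a cycle, H\`an, Retter, R\"odl and Schacht \cite{HRRS} used hypergraph containers to preserve the girth with a singly exponential bound. These results use random graphs, which are of no help with the girth of a general $F$: if $F$ has large average degree, then a binomial random graph that contains $F$ also contains many $4$-cycles.

For general $F$ two proofs are known. Reiher and R\"odl nest many applications of the partite construction. Hubi\v{c}ka and Ne\v{s}et\v{r}il \cite{HN} recently gave a short proof of the girth statement, without the forest structure but with a density strengthening. They modify the host graph once or more for each edge of an auxiliary Ramsey graph, and each modification can cost an exponential. Thus both constructions take a number of exponential steps which grows with $F$ and $r$. To our knowledge, no bound by a tower of fixed height was known, even for two colours and girth five. Our main result gives such a bound in general.

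We need two definitions. An \emph{$F$-forest} is a union of copies $F_1,\dots,F_m$ of $F$ in which each $F_j$ meets $F_1\cup\dots\cup F_{j-1}$ in at most one vertex, or exactly in a common edge. Set $\tw_0(x)=x$ and $\tw_{h+1}(x)=2^{\tw_h(x)}$. Throughout, $\poly(\cdot)$ stands for a polynomial whose degree and coefficients are absolute constants.

\begin{theorem}\label{thm:main}
For every $n$-vertex graph $F$ and all integers $r\ge2$ and $\ell\ge3$, there is a graph $G$ with at most $\tw_{18}(\poly(n,r,\ell))$ vertices such that
\begin{enumerate}[(P1)]
\item\label{P1} $G\to(F)_r$, and
\item\label{P2} every set of at most $\ell$ vertices of $G$ induces a graph isomorphic to an induced subgraph of an $F$-forest.
\end{enumerate}
\end{theorem}

Without the bound, this is the graph case of \cite[Theorem 1.6]{RR}. To see how it is used, take $\ell=n+1$. A shortest cycle and a clique are induced subgraphs which cannot be disconnected by deleting a vertex or the ends of an edge. In an $F$-forest, every such subgraph lies in a single copy of $F$. This gives the following.

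\begin{corollary}\label{cor:girth}
For every $n$-vertex graph $F$ containing a cycle and every $r\ge2$, there is a graph $G\to(F)_r$ with at most $\tw_{18}(\poly(n,r))$ vertices which has the same girth and the same clique number as $F$.
\end{corollary}

A further application is given in Section~\ref{sec:application}. We have not optimised the height $18$, and we know of no reason why more than one exponential should be needed. The theorems in \cite{HN,RR} also cover hypergraphs, whereas our bound is only for graphs. The proof does not use either of those theorems.

\subsection{Proof outline}

Suppose, for illustration, that we only want to preserve girth five. Fix a colouring of a host graph $G$. For every small graph $T$ of girth at least five, pick a random copy of $T$ in $G$ and read off its colours. We build $G$ so that these random colourings are nearly \emph{consistent}: for $T\subseteq T'$, the colouring of $T'$ restricted to $T$ is distributed almost like the colouring of $T$. It then remains to show that a consistent colouring makes $F$ monochromatic with positive probability.

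Ramsey's theorem does not apply directly, as cliques receive no colouring. However, suppose we can label the vertices so that edges behave as if they were coloured independently, according to the labels of their ends. Labels make sense on isolated vertices, so this rule also colours cliques, and we are done.

To find the labels, we use a union of copies of $F-uv$ with far fewer edges than copies. Its colouring carries little information per copy. Consequently, whatever a copy reveals about the pair $uv$ can be predicted from other copies, none of which contains both $u$ and $v$. We record the colours of these copies in the labels and repeat. Many rounds are needed, but each one multiplies the size of the relevant graphs by the same factor. For the forest structure, we run this argument on an auxiliary graph of large girth and then transfer the result to $F$.

The graph $G$ must satisfy many consistency constraints at once. We assign each constraint to its own random collection of copies, in a system where two copies share at most an edge. All constraints are then imposed by one gluing operation. Since the overlaps are so small, the gluing takes only four exponentials.

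Several ingredients come from earlier work. Consistent random structures, and the method of assigning roles to copies at random, are taken from Angel, Kechris and Lyons \cite{AKL} and Braunfeld, Jahel and Marimon \cite{BJM}. A related selection argument appears in \cite[Lemma 3.4]{HN}. The gluing uses Otto's construction of groups without short coset cycles \cite{Otto12,Otto18}, which also informs \cite{HN}. The graph $\Sigma$ in Section~\ref{sec:host} is a standard construction for extending partial automorphisms (see \cite{HKN}). The energy increment is that of the Frieze--Kannan regularity lemma \cite{FK}.

\section{Proof of the main theorem}

If $F$ has at most one edge, we can take $G=F$. From now on we fix $F$ with at least two edges, together with $r$ and $\ell$. Logarithms are natural. An \emph{embedding} is an injective homomorphism, not necessarily induced.

\begin{definition}
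An \emph{atom} is a connected graph which cannot be disconnected by deleting one vertex or two adjacent vertices. Let $\cC$ be the class of graphs in which every induced atom with at most $\ell$ vertices is isomorphic to an induced subgraph of $F$.
\end{definition}

The class $\cC$ contains $F$ and is closed under induced subgraphs. It contains every graph of girth greater than $\ell$, since the only trees which are atoms are $K_1$ and $K_2$.

\begin{definition}
A \emph{consistent colouring of order $L$} assigns to every $T\in\cC$ with $v(T)\le L$ a random colouring $c_T\colon E(T)\to[r]$, such that $c_{T'}\circ\phi$ is distributed as $c_T$ for every embedding $\phi\colon T\to T'$ between two such graphs.
\end{definition}

The proof rests on the following two lemmas.

\begin{lemma}\label{lemma:mono}
There is $L$ with $n\le L\le\tw_6(\poly(n,r,\ell))$ such that, in every consistent colouring of order $L$, the colouring $c_F$ is monochromatic with positive probability.
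\end{lemma}

\begin{lemma}\label{lemma:host}
For every $L\ge n$ there is $G\in\cC$, with at most $\tw_{12}(\poly(L,r,\ell))$ vertices, which has the following property. If $G\not\to(F)_r$, then there is a consistent colouring of order $L$ in which $c_F$ is never monochromatic.
\end{lemma}

We prove them in Sections~\ref{sec:labels} and~\ref{sec:host}, and first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lemma:host} with $L$ from Lemma~\ref{lemma:mono}. The resulting graph $G\in\cC$ has the required order and satisfies \ref{P1}.

We check \ref{P2} for $Y\subseteq V(G)$, $|Y|\le\ell$, by induction on $|Y|$. If $G[Y]$ is an atom, then it is induced in $F$. Otherwise it is the union of two proper induced subgraphs which meet in a clique $Z$ with at most two vertices. Each of them is induced in an $F$-forest, and we glue the two forests along $Z$.

The result is again an $F$-forest. Indeed, join each copy in a forest to an earlier copy containing its intersection with its predecessors. This arranges the copies in a tree, and they may be listed starting from any root. In the second forest we start from a copy containing $Z$.
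\end{proof}

Both lemmas use systems of copies with many more copies than edges. A \emph{tree decomposition} of a set $Y$ is a tree whose nodes are subsets of $Y$, called \emph{bags}, such that the bags containing any given element form a non-empty subtree. For a tree decomposition of a graph we also require every edge to lie in a bag.

Call a set of vertices \emph{large} if it has at least three elements or consists of two non-adjacent vertices. If neither of two neighbouring bags contains the other, then their intersection separates the graph. Hence
\begin{equation}\label{eq:large}
\text{in a tree decomposition of an atom, incomparable neighbouring bags meet in a large set.}
\end{equation}
An indexed family of sets, called \emph{cells}, is \emph{$\ell$-acyclic} if the following holds for every non-empty subset $Y$ of its union with $|Y|\le\ell$: the maximal sets among the intersections of $Y$ with a cell are the bags of a tree decomposition of $Y$.

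\begin{lemma}\label{lemma:dense}
Let $T$ be a graph with at least one edge, and let $0<\zeta<1$. There is a graph $S$ which is a union of copies $S_1,\dots,S_M$ of $T$, where $M,v(S)\le\tw_3(\poly(v(T),\ell,\log(1/\zeta)))$, such that:
\begin{enumerate}[(S1)]
\item\label{S1} the vertices of $S$ have \emph{names} in $V(T)$, and the name map is an isomorphism from each $S_j$ to $T$;
\item\label{S2} no large set lies in two of the copies;
\item\label{S3} $e(S)\le\zeta M$;
\item\label{S4} the sets $V(S_j)$ form an $\ell$-acyclic family;
\item\label{S5} if any new edges are added inside the copies, then every induced atom with at most $\ell$ vertices in the resulting graph lies in one copy.
\end{enumerate}
\end{lemma}

By \ref{S1} and \ref{S2}, the copies are induced, and an edge added to one copy has its two ends together in no other copy. We prove Lemma~\ref{lemma:dense} in Section~\ref{sec:unfold}.

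\section{Regular labellings}\label{sec:labels}

A \emph{labelling} of a consistent colouring consists of random maps $\tau_T$ from $V(T)$ to a fixed finite set, defined jointly with $c_T$, such that the pairs $(c_T,\tau_T)$ are consistent under embeddings. We usually omit the subscript $T$. On a single edge $uv$, set
$$
W_i(a,a')=\Pr[c(uv)=i\mid\tau(u)=a,\ \tau(v)=a'].
$$
By consistency $W_i$ is symmetric, and the labels of any two distinct vertices, adjacent or not, are distributed as $(\tau(u),\tau(v))$.

The \emph{model} $c^*$ is obtained as follows: given $(c,\tau)$, colour the edges independently, giving $xy$ colour $i$ with probability $W_i(\tau(x),\tau(y))$. The triples $(c,c^*,\tau)$ are again consistent. Put
$$
f_i(e)=\mathbf 1[c(e)=i]-\mathbf 1[c^*(e)=i].
$$

\begin{definition}
Let $B\in\cC$. A labelling is \emph{$(B,\delta)$-regular} if $|\E[f_i(e)\Phi]|\le\delta$ for all $e\in E(B)$, all $i\in[r]$, and every $[-1,1]$-valued function $\Phi$ of the restriction of $(c,c^*)$ to $E(B)\setminus\{e\}$.
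\end{definition}

\begin{lemma}\label{lemma:regular}
Let $B$ be a graph of girth greater than $\ell$, with at least two edges and at most $b$ vertices, and let $0<\delta<1$. There is an integer $\Lambda\le\tw_3(\poly(b,r,\ell,\log(1/\delta)))$ such that the following holds for all $L_0\ge b$. Every consistent colouring of order $L_0\Lambda^{\lceil4/\delta^2\rceil}$, when restricted to order $L_0$, has a $(B,\delta)$-regular labelling.
\end{lemma}

We first show how Lemma~\ref{lemma:mono} follows.

\begin{proof}[Proof of Lemma~\ref{lemma:mono}]
Let $R=r^{rn}$, so that every $r$-colouring of $K_R$ contains a monochromatic $K_n$, and set $\eps=1/(rn^2R^n)$.

For each edge $e=uv$ of $F$, apply Lemma~\ref{lemma:dense} to $F-e$ with $\zeta=\eps^2/(8\log r)$, obtaining $S^e$. Add the missing edge to each copy, and call the result $\hat S^e$. By \ref{S5} we have $\hat S^e\in\cC$. The added edges are distinct, and they form the subgraph $B^e$ of $\hat S^e$ induced by the vertices named $u$ or $v$. A copy contains only two such vertices, so \ref{S5} shows that $B^e$ has girth greater than $\ell$.

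Let $B$ be the disjoint union of the graphs $B^e$. Set $b=\max\{v(B),e(B)\}$ and $\delta=\exp(-b)$, and let $L_0$ be the maximum of $R$, $b$ and the numbers $v(S^e)$. Then $L_0\le\tw_3(\poly(n,r,\ell))$. Take $\Lambda$ from Lemma~\ref{lemma:regular} and put
$$
L=L_0\Lambda^{\lceil4/\delta^2\rceil}\le\tw_6(\poly(n,r,\ell)).
$$
Given a consistent colouring of order $L$, fix a $(B,\delta)$-regular labelling of order $L_0$.

\begin{claim}\label{claim:transfer}
This labelling is $(F,\eps)$-regular.
\end{claim}

Assume the claim for now. Replacing $c$ by $c^*$ one edge at a time gives, for every colour $i$,
$$
\big|\Pr[c_F\equiv i]-\Pr[c_F^*\equiv i]\big|\le e(F)\eps\le n^2\eps/2.
$$
Sample the labels of the edgeless graph on $[R]$, and colour all pairs of its vertices by the rule defining the model. Every injection $V(F)\to[R]$ gives a colouring of $F$ distributed as $c_F^*$. There are at most $R^n$ injections, and at least one of them gives a monochromatic colouring. Hence $c_F^*$ is monochromatic with probability at least $R^{-n}$. It follows that $c_F$ is monochromatic with probability at least $R^{-n}-rn^2\eps/2>0$.
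\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:transfer}]
Fix $e$, $i$ and $\Phi$. Write $S=S^e$, let $M$ be its number of copies, and work in $\hat S^e$. Let $g_j$ be the value of $f_i$ on the edge added to $S_j$, and let $a_j$ be the value of $\Phi$ on $S_j$. By consistency,
$$
M\,\E[f_i(e)\Phi]=\E\sum_{j=1}^M a_jg_j.
$$
The vector $(a_j)$ is determined by the values of $(c,c^*)$ on $S$. It therefore lies in a fixed set $\mathcal V\subseteq[-1,1]^M$ of size at most $r^{2e(S)}$.

Regularity for $B$ gives $|\E\prod_{j\in I}g_j|\le\delta$ for all non-empty $I\subseteq[M]$. For a fixed $w\in\mathcal V$, convexity of the exponential and expansion of the product give
$$
\E\exp\Big(\eps\sum_jw_jg_j\Big)\le\E\prod_j(\cosh\eps+w_jg_j\sinh\eps)\le(\cosh\eps)^M+\delta\exp(\eps M)\le2\exp(\eps^2M/2),
$$
where we used $M\le b$. Summing over $\mathcal V$ and applying Jensen's inequality and \ref{S3},
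$$
\eps\,\E\max_{w\in\mathcal V}\sum_jw_jg_j\le\log\big(2r^{2e(S)}\big)+\eps^2M/2\le4e(S)\log r+\eps^2M/2\le\eps^2M.
$$
Thus $\E[f_i(e)\Phi]\le\eps$. The same argument applies to $-\Phi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:regular}]
For each $e\in E(B)$, fix a system given by Lemma~\ref{lemma:dense} for $B-e$ with $\zeta=\delta^4/(256\log r)$. Let $M_0$ be the largest number of copies in these systems, and set
$$
m=\lceil32/\delta^2\rceil,\qquad\Lambda=3(M_0+m)b.
$$
The \emph{energy} of a labelling is $\sum_i\E\,W_i(\tau(u),\tau(v))^2\in[0,1]$. We show that a labelling of order $L'\ge\Lambda$ which is not $(B,\delta)$-regular can be replaced by one of order $\lfloor L'/\Lambda\rfloor$ whose energy is larger by more than $\delta^2/4$. Starting from constant labels, this can happen fewer than $4/\delta^2$ times, which proves the lemma.

Suppose then that $|\E[f_i(e)\Phi]|>\delta$, where $e=uv$, and put $J=B-e$. To \emph{attach a gadget} at an ordered pair $(x,y)$ of distinct vertices means to add a new copy of $J$, identifying $u$ with $x$ and $v$ with $y$. We call $x$ and $y$ its \emph{terminals}.

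Attaching a gadget preserves membership in $\cC$. Indeed, let $Y$ induce an atom with at most $\ell$ vertices, and suppose it contains a non-terminal vertex of the gadget. Let $D$ be the component of that vertex in the subgraph of the gadget induced by $Y$. Every $u$--$v$ path in $J$ has more than $\ell$ vertices, so $D$ is a tree containing at most one terminal. No other vertex of $D$ has a neighbour in $Y\setminus V(D)$. Hence $Y=V(D)$, and the atom is $K_1$ or $K_2$.

\paragraph{A predictor.}
Let $S$ be the system fixed for $J$, with copies $S_1,\dots,S_M$. It lies in $\cC$ by \ref{S5}. Let $u_j,v_j$ be the vertices of $S_j$ named $u,v$. The pairs $(u_j,v_j)$ are distinct by \ref{S2}. Attach a gadget $J_j$ at each of them, and let $X_j$ and $Y_j$ be the values of $\Phi$ on $J_j$ and $S_j$, respectively.

The vector $\mathbf Y=(Y_j)$ takes at most $r^{2e(S)}$ values. Writing $X_{<j}=(X_1,\dots,X_{j-1})$, the chain rule for mutual information gives
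$$
\sum_{j=1}^MI(X_j;Y_j\mid X_{<j})\le I(X_1,\dots,X_M;\mathbf Y)\le2e(S)\log r\le\delta^4M/128.
$$
Fix $j$ whose term is at most $\delta^4/128$, and let $\Psi=\E[X_j\mid X_{<j}]$. Pinsker's inequality, applied conditionally on $X_{<j}$, and Jensen's inequality give
$$
|\E[(X_j-\Psi)Y_j]|\le\sqrt{2I(X_j;Y_j\mid X_{<j})}\le\delta^2/8.
$$
Since $\E[(X_j-\Psi)\Psi]=0$, we obtain
\begin{equation}\label{eq:cov}
|\E[(X_j-\Psi)(Y_j-\Psi)]|\le\delta^2/8.
\end{equation}

Let $P$ consist of $J_1,\dots,J_{j-1}$ and the vertices $u_j,v_j$. Then $\Psi$ is a $[-1,1]$-valued function of the values of $(c,c^*)$ on $P$. No gadget of $P$ has both $u_j$ and $v_j$ as terminals. Moreover, $P$ meets $S_j$ only in $u_j$ and $v_j$, because its vertices in $S$ are all named $u$ or $v$. So $P\cup J_j\cup S_j$ is isomorphic to $P$ with two gadgets attached at $(u_j,v_j)$.

Now add to $P$ the edge $u_jv_j$ and $m$ gadgets at $(u_j,v_j)$. This graph arises from an edge and isolated vertices by attaching gadgets, so it lies in $\cC$. Let $\Phi_1,\dots,\Phi_m$ be the values of $\Phi$ on the $m$ new gadgets, and put
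$$
f=\mathbf 1[c(u_jv_j)=i]-W_i(\tau(u_j),\tau(v_j)).
$$
Each new gadget forms a copy of $B$ with the edge $u_jv_j$. By the definition of the model, $\E[f\Phi_s]=\E[f_i(e)\Phi]$ for every $s$. By consistency, \eqref{eq:cov} holds with any two distinct $\Phi_s,\Phi_{s'}$ in place of $X_j,Y_j$. The Cauchy--Schwarz inequality now gives
$$
\Big|\E\Big[f\cdot\frac1m\sum_{s=1}^m(\Phi_s-\Psi)\Big]\Big|\le\Big(\frac4m+\frac{\delta^2}8\Big)^{1/2}\le\frac\delta2.
$$
Therefore
\begin{equation}\label{eq:corr}
|\E[f\Psi]|>\delta/2.
\end{equation}
All graphs used so far have at most $\Lambda$ vertices.

\paragraph{New labels.}
Let $Z$ consist of the terminals of $P$ other than $u_j,v_j$, together with the gadgets of $P$ which avoid $u_j$ and $v_j$. For $T\in\cC$, form $T^+$ from the disjoint union of $T$ and $Z$ as follows. For each $x\in V(T)$, attach a gadget at $(x,z)$ whenever $P$ has one at $(u_j,z)$, and a gadget at $(z,x)$ whenever $P$ has one at $(z,v_j)$. Then $T^+\in\cC$ and $v(T^+)\le\Lambda\max\{v(T),1\}$.

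Sample $(c,c^*,\tau)$ on $T^+$ and keep $c$ on $T$. The new label $\tau'(x)$ records $\tau(x)$ and the values of $(c,c^*)$ on $Z$ and on the gadgets attached to $x$. Every embedding $T\to T'$ extends canonically to $T^+\to(T')^+$. Hence $\tau'$ is a labelling of the same colouring, of order $\lfloor L'/\Lambda\rfloor$. Let $W_i'$ be the corresponding functions.

When $T$ is the edge $u_jv_j$, the graph $T^+$ contains $P+u_jv_j$, and $\Psi$ is a function of $(\tau'(u_j),\tau'(v_j))$. The conditional expectation of $f$ given these two labels is $W_i'-W_i$. So \eqref{eq:corr} yields $\E(W_i'-W_i)^2>\delta^2/4$. As $\tau'$ determines $\tau$, the energy increases by $\sum_{k\in[r]}\E(W_k'-W_k)^2>\delta^2/4$.
\end{proof}

\section{The host graph}\label{sec:host}

A \emph{pattern} on a graph $T$ is an $r$-colouring of some of its edges. A colouring \emph{shows} a pattern if it extends it. We need the following sampling lemma.

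\begin{lemma}\label{lemma:sample}
Let $t\in\mathbb N$ and $0<\eta<1$, and let $S$ be given by Lemma~\ref{lemma:dense} for $T$ and $\zeta=\eta^2/(10t^2\log r)$. The copies can be partitioned into $t$ non-empty classes such that the following holds for every $r$-colouring of $S$ and every pattern $\sigma$ on $T$. In each class, the proportion of copies showing $\sigma$ is within $\eta$ of this proportion among all copies.
\end{lemma}

\begin{proof}
Take a random partition into classes whose sizes differ by at most one. By \ref{S3} we have $M\ge t$, so each class has size at least $M/(2t)$. By Hoeffding's inequality for sampling without replacement \cite{Hoe}, a given class, colouring and pattern fail with probability at most $2\exp(-\eta^2M/t)\le2r^{-10te(S)}$. There are at most $t\,r^{e(S)}(r+1)^{e(T)}\le t\,r^{3e(S)}$ such triples, so a union bound completes the proof.
\end{proof}

The next lemma gives approximate consistency for induced embeddings.

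\begin{lemma}\label{lemma:induced}
Let $L'\ge n$ and $0<\eta<1$. There is $G\in\cC$, with at most $\tw_8(\poly(L',r,\ell,\log(1/\eta)))$ vertices, such that for every $r$-colouring $\chi$ of $G$ there are random colourings $c_T$, for $T\in\cC$ with $v(T)\le L'$, with the following properties:
\begin{enumerate}[(a)]
\item\label{ia} every value of $c_T$ is the pull-back of $\chi$ along an induced embedding $T\to G$;
\item\label{ib} for every induced embedding $\phi\colon T\to T'$ and every pattern $\sigma$ on $T$, the probabilities that $c_T$ and $c_{T'}\circ\phi$ show $\sigma$ differ by at most $2\eta$.
\end{enumerate}
\end{lemma}

Before proving it, we use it to obtain exact consistency for all embeddings.

\begin{proof}[Proof of Lemma~\ref{lemma:host}]
Let $N\le(L+1)(r+1)^{L^2}$ be the number of pairs $(T,\sigma)$ in which $T\in\cC$ has vertex set $[k]$ for some $k\le L$, and $\sigma$ is an $r$-colouring of $T$. Set $\eta=1/(10(N+1)!)$. For every such $T$ with an edge, fix a system and a partition given by Lemma~\ref{lemma:sample} with $t=2$. Let $L'$ be the maximum of $L$ and the orders of these systems, so that $L'\le\tw_4(\poly(L,r,\ell))$. Lemma~\ref{lemma:induced} gives $G\in\cC$ of the required order.

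Suppose that some $r$-colouring of $G$ has no monochromatic induced $F$, and consider the resulting $c_T$. By \ref{ia}, $c_F$ is never monochromatic. We claim that, among graphs with at most $L$ vertices, \ref{ib} holds for all embeddings with error $8\eta$. Every embedding is the inclusion of a spanning subgraph followed by an induced embedding. So it suffices to obtain error $6\eta$ when $T$ is a spanning subgraph of $T'$. We may assume that $T$ has an edge.

In the system fixed for $T$, complete each copy in the first class to a copy of $T'$. The resulting graph $\hat S$ lies in $\cC$ by \ref{S5}, and all the copies of $T'$ and $T$ in the respective classes are induced. Let $p_1$ and $p_2$ be the expected proportions of copies in the two classes which show $\sigma$ under $c_{\hat S}$. Lemma~\ref{lemma:sample} gives $|p_1-p_2|\le2\eta$. By \ref{ib}, $p_1$ and $p_2$ are within $2\eta$ of the probabilities that $c_{T'}$ and $c_T$ show $\sigma$, respectively. This proves the claim.

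Consider now the linear programme with $N+1$ non-negative variables $p(T,\sigma)$ and $z$, where we take $V(F)=[n]$. We minimise $z$ subject to $\sum_\sigma p(T,\sigma)=1$ for each $T$, to $p(F,\sigma)=0$ for monochromatic $\sigma$, and to
$$
\Big|p(T,\sigma)-\sum_{\sigma'\colon\sigma'\circ\phi=\sigma}p(T',\sigma')\Big|\le z
$$
for all embeddings $\phi\colon T\to T'$ and all $\sigma$. We have shown that the optimum is at most $8\eta<1/(N+1)!$. It is attained at a vertex of the feasible region, and all coefficients lie in $\{0,\pm1\}$. By Cramer's rule it is a rational number with denominator at most $(N+1)!$, so it is zero. An optimal solution is the desired consistent colouring.
\end{proof}

The gluing in Lemma~\ref{lemma:induced} is performed by the following lemma, which we prove in Section~\ref{sec:unfold}.

\begin{lemma}\label{lemma:unfold}
Let $(A_j)_{j\in X}$ be a non-empty finite family of subsets of a finite set $V$. Suppose either that $d=2$ and every $A_j$ has at most two elements, or that $d=3$ and any three elements of $V$ lie together in $A_j$ for at most one $j$. Then there is a group $K$ of order at most $\tw_{d+1}(O(\ell|X|))$, generated by involutions $(t_j)_{j\in X}$, such that the subgroups $K(Y)=\langle t_j\colon Y\subseteq A_j\rangle$ satisfy:
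\begin{enumerate}[(U1)]
\item\label{U1} there is a homomorphism $K\to\mathbb F_2^X$ sending each $t_j$ to the $j$-th basis vector;
\item\label{U2} $K(Y)=\bigcap_{a\in Y}K(a)$ for all non-empty $Y\subseteq V$, where $K(a)=K(\{a\})$;
\item\label{U3} the cells $V_\kappa=\{(a,\kappa K(a))\colon a\in V\}$, for $\kappa\in K$, form an $\ell$-acyclic family.
\end{enumerate}
\end{lemma}

We say that $(a,\kappa K(a))$ lies \emph{above} $a$. By \ref{U2}, the cells $V_\kappa$ and $V_{\kappa'}$ have the same elements above $Y$ exactly when $\kappa^{-1}\kappa'\in K(Y)$.

\begin{proof}[Proof of Lemma~\ref{lemma:induced}]
Let $\Sigma$ be the graph on $[L']\times\{0,1\}^{L'}$ in which $(i,s)$ and $(i',s')$ are adjacent if $i\ne i'$ and $s_{i'}\ne s'_i$. For a graph $T$ with $v(T)\le L'$, define a random induced embedding $\phi_T\colon T\to\Sigma$ as follows. Choose an injection $\lambda\colon V(T)\to[L']$ uniformly. Then choose vectors $s^x$ uniformly, subject to $s^x_{\lambda(y)}\ne s^y_{\lambda(x)}$ holding exactly for the edges $xy$ of $T$. Set $\phi_T(x)=(\lambda(x),s^x)$. Different pairs of vertices constrain disjoint pairs of bits. Hence the restriction of $\phi_T$ to an induced subgraph $T_0$ is distributed as $\phi_{T_0}$.

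\paragraph{Construction of $G$.}
Let $\cU$ be the family of sets $U\subseteq V(\Sigma)$ with $\Sigma[U]\in\cC$, including $\varnothing$. A \emph{task} is a pair $(U,U')$ of members of $\cU$ with $U\subsetneq U'$. The number $t$ of tasks is at most $3^{v(\Sigma)}$. Apply Lemma~\ref{lemma:sample} to $\Sigma$, obtaining a system $S$ with copies $S_1,\dots,S_M$ and one class for each task. Let $(U_j,U_j')$ be the task of $S_j$, and let $A_j$ be the set of vertices of $S_j$ with names in $U_j$.

By \ref{S2}, Lemma~\ref{lemma:unfold} applies to $V=V(S)$ and $(A_j)_{j\in[M]}$ with $d=3$. Put a copy of $S$ on every cell $V_\kappa$, and let $\hat G$ be their union. Since $\hat G$ projects homomorphically to $S$, these copies are induced. A vertex above $a$ inherits the name of $a$. Let $V_{\kappa,j}$ be the part of $V_\kappa$ above $S_j$, which induces a copy of $\Sigma$. Passing from $L'$ to $\Sigma$, to $S$ and to $\hat G$ costs one, three and four exponentials, respectively, so $\hat G$ has the stated order.

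By \ref{U1}, we can define subfamilies $\mu(\kappa)\subseteq\cU$ by
$$
\mu(1)=\{\varnothing\},\qquad\mu(\kappa t_j)=\mu(\kappa)\mathbin{\triangle}\{U_j,U_j'\}.
$$
Each $\mu(\kappa)$ has odd size, and so is non-empty. Let $G$ be the subgraph of $\hat G$ induced by those vertices $(a,\kappa K(a))$ whose name belongs to every member of $\mu(\kappa)$. This condition does not depend on the representative $\kappa$: if $a\in A_j$, then the name of $a$ lies in both $U_j$ and $U_j'$.

\paragraph{$G$ lies in $\cC$.}
Let $Y$ induce an atom in $G$, with $|Y|\le\ell$. Take the tree decomposition of $G[Y]$ given by \ref{U3}. Neighbouring bags lie in different cells, and their intersection is non-empty. By \ref{U2}, this intersection lies above a subset of some $A_j$, and hence of some $S_j$.

Each bag lies in a copy of $S$, so by \ref{S4} it has a tree decomposition of its own. Every edge of the bag, and its intersection with every neighbouring bag, is contained in one of these smaller bags. Joining the smaller trees at the bags which contain the intersections gives a tree decomposition of $G[Y]$ in which every bag lies in some $V_{\kappa,j}$. After merging bags, we may assume that neighbouring bags are incomparable.

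Suppose that two neighbouring bags lie in $V_{\kappa,j}$ and $V_{\kappa',j'}$. By \eqref{eq:large}, they meet above a large subset of $V(S)$. By \ref{S2}, only one copy contains this subset. Thus $j'=j$, and \ref{U2} gives $\kappa'\in\{\kappa,\kappa t_j\}$. As the tree is connected, there are $\kappa$ and $j$ with
$$
Y\subseteq V_{\kappa,j}\cup V_{\kappa t_j,j}.
$$
One of $\mu(\kappa)$ and $\mu(\kappa t_j)$ contains $U_j$, say $\mu(\kappa)$. Then all vertices of $G$ in $V_{\kappa,j}$ lie above $A_j$, so they also belong to $V_{\kappa t_j,j}$. Hence $Y\subseteq V_{\kappa t_j,j}$. For any $U\in\mu(\kappa t_j)$, the name map now identifies $G[Y]$ with an induced atom in $\Sigma[U]\in\cC$. So $G[Y]$ is isomorphic to an induced subgraph of $F$.

\paragraph{The random colourings.}
For $U\in\cU$, let $D_U=\{\kappa\colon\mu(\kappa)=\{U\}\}$. If $S_j$ has task $(U,U')$, then $\kappa\mapsto\kappa t_j$ is a bijection from $D_U$ to $D_{U'}$. Since $1\in D_\varnothing$, all the sets $D_U$ are non-empty. For $\kappa\in D_U$, the vertices of $V_{\kappa,j}$ with names in $U$ induce a copy of $\Sigma[U]$ in $G$. Given $\chi$, let $\nu_U$ be the distribution of the colouring of this copy, for independent uniform $\kappa\in D_U$ and $j\in[M]$.

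Fix a task $(U,U')$ and a pattern $\sigma$ on $\Sigma[U]$. For each $\kappa$, extend $\chi$ arbitrarily to the copy of $S$ on $V_\kappa$ and apply Lemma~\ref{lemma:sample}. Under both $\nu_U$ and $\nu_{U'}$, restricting $j$ to the class of $(U,U')$ changes the probability of showing $\sigma$ by at most $\eta$. After this restriction the two probabilities are equal, because $V_{\kappa,j}$ and $V_{\kappa t_j,j}$ have the same vertices with names in $U$. So the original probabilities differ by at most $2\eta$.

Finally, define $c_T$ by sampling $\phi_T$, letting $U$ be its image, and pulling back a sample from $\nu_U$. Property \ref{ia} is immediate. Property \ref{ib} follows from the previous paragraph and the restriction property of $\phi_T$.
\end{proof}

\section{Acyclic unfoldings}\label{sec:unfold}

It remains to prove Lemmas~\ref{lemma:dense} and~\ref{lemma:unfold}. We begin by deducing the former from the latter.

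\begin{proof}[Proof of Lemma~\ref{lemma:dense}]
Let $q=\lceil\log_2(e(T)/\zeta)\rceil$. Apply Lemma~\ref{lemma:unfold} with $d=2$ to $V=V(T)$ and the family of edges of $T$, each repeated $q$ times. Put a copy of $T$ on each of the $M=|K|$ cells. Properties \ref{S1} and \ref{S4} are immediate. If $Y\subseteq V(T)$ is large, then $K(Y)$ is trivial, which gives \ref{S2}. If $Y$ is an edge, then $|K(Y)|\ge2^q$ by \ref{U1}. So every edge of $S$ lies in at least $2^q$ copies, which gives \ref{S3}.

For \ref{S5}, apply \ref{S4} to the vertex set of the atom. Two neighbouring bags would be incomparable and lie in different copies, contradicting \eqref{eq:large} and \ref{S2}. Hence there is only one bag.
\end{proof}

The next proof follows Otto's construction \cite{Otto12,Otto18}. There, one round is used for each possible number of generators. We only treat a family of sets of generators which has small depth, and use one round for each level of this family.

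\begin{proof}[Proof of Lemma~\ref{lemma:unfold}]
Let $\cA$ consist of $\varnothing$ and the sets $\alpha_Y=\{j\colon Y\subseteq A_j\}$, for non-empty $Y\subseteq V$. It is closed under intersection. The \emph{level} of $\alpha\in\cA$ is the largest length of a strictly decreasing sequence of non-empty members of $\cA$ starting at $\alpha$; the empty set has level $0$. In any such sequence $\alpha_{Y_1}\supsetneq\alpha_{Y_2}\supsetneq\cdots$ we may assume $Y_1\subsetneq Y_2\subsetneq\cdots$. Thus $|Y_3|\ge3$, and the hypothesis shows that all levels are at most $d$.

\paragraph{Chains.}
Let $K$ be a group generated by involutions $(t_j)_{j\in X}$, and write $K_\alpha=\langle t_j\colon j\in\alpha\rangle$. A \emph{chain} over $K$ is specified by $\alpha_1,\dots,\alpha_k\in\cA$, where $1\le k\le\ell$, and elements $\gamma_i\in K_{\alpha_i}$ satisfying
\begin{equation}\label{eq:chain}
\gamma_i\notin K_{\alpha_{i-1}\cap\alpha_i}K_{\alpha_i\cap\alpha_{i+1}}\qquad(1<i<k).
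\end{equation}
Take disjoint copies $C_i$ of the groups $K_{\alpha_i}$, called \emph{links}. For $i<k$ and $\beta\in K_{\alpha_i\cap\alpha_{i+1}}$, identify $\gamma_i\beta\in C_i$ with $\beta\in C_{i+1}$. Condition \eqref{eq:chain} says that the two glued parts of a link are disjoint. So every point lies in one link or in two consecutive links.

A letter $j\in X$ acts by right multiplication with $t_j$ on each link $C_i$ with $j\in\alpha_i$, and fixes all other points. This is a well-defined permutation whose square is the identity. The level of the chain is the largest level of the $\alpha_i$. We say that $K$ \emph{respects} the chain if every word in the letters which equals $1$ in $K$ acts trivially on it.

If $K$ respects the chain with the single link $K_\alpha$, then
\begin{equation}\label{eq:intersect}
K_\alpha\cap K_{\alpha'}=K_{\alpha\cap\alpha'}\qquad\text{for every }\alpha'\subseteq X.
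\end{equation}
Indeed, let $\gamma$ lie in the intersection. Written as a word in $\alpha$, it moves the point $1$ to $\gamma$. Written as a word in $\alpha'$, it moves $1$ to a point of $K_{\alpha\cap\alpha'}$.

\paragraph{The group.}
Let $K^1=\mathbb F_2^X$. Given $K^s$, let $K^{s+1}$ be the permutation group generated by the letters acting on the disjoint union of $K^s$, by right multiplication, and all chains over $K^s$ of level at most $s$. There is a natural surjection $K^{s+1}\to K^s$.

We show by induction that $K^s$ respects all chains over $K^s$ of level less than $s$. This is trivial for $s=1$. For the inductive step, it suffices to show that the surjection is injective on $K^{s+1}_\alpha$ whenever $\alpha$ has level at most $s$. In that case the chains of level at most $s$ over $K^{s+1}$ are the same as those over $K^s$, and $K^{s+1}$ respects them by construction.

Fix such an $\alpha$, a word $w$ in $\alpha$ which equals $1$ in $K^s$, and a chain over $K^s$ of level at most $s$. We must show that $w$ acts trivially on the chain. Split each link $C_i$ into \emph{pieces}, the left cosets of $K^s_{\alpha\cap\alpha_i}$. We have
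$$
K^s_{\alpha\cap\alpha_i}\cap K^s_{\alpha_i\cap\alpha_{i\pm1}}=K^s_{\alpha\cap\alpha_i\cap\alpha_{i\pm1}}.
$$
This is clear if $\alpha_i\subseteq\alpha$. Otherwise $\alpha\cap\alpha_i$ has level less than $s$, and \eqref{eq:intersect} applies.

Consequently, a piece of $C_i$ meets at most one piece of $C_{i+1}$ and at most one piece of $C_{i-1}$. Each non-empty overlap is a coset of the corresponding group $K^s_{\alpha\cap\alpha_i\cap\alpha_{i\pm1}}$. Every orbit of the letters in $\alpha$ is therefore a union of pieces in consecutive links. Choosing base points in the overlaps shows that these pieces form a chain with the sets $\alpha\cap\alpha_i$ in place of $\alpha_i$.

If one of these sets equals $\alpha$, then the orbit is a single copy of $K^s_\alpha$. Otherwise the orbit is a chain of level less than $s$, which $K^s$ respects. In both cases $w$ acts trivially on the orbit. This completes the induction.

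Set $K=K^{d+1}$. It respects all chains, so \eqref{eq:intersect} gives \ref{U2}, and the surjection onto $K^1$ gives \ref{U1}. As $|\cA|\le2^{|X|}\le|K^s|$, the group $K^{s+1}$ acts faithfully on at most $|K^s|^{O(\ell)}$ points. Hence $\log|K^{s+1}|\le|K^s|^{O(\ell)}$, which yields the bound on $|K|$.

\paragraph{Acyclicity.}
Let $3\le k\le\ell$, and let $Q_1,\dots,Q_k$ be left cosets of groups $K_{\alpha_1},\dots,K_{\alpha_k}$, with $\alpha_i\in\cA$, such that cyclically consecutive cosets intersect. We claim that some three consecutive cosets have a common element.

Choose $\kappa_i\in Q_i\cap Q_{i+1}$, with indices modulo $k$, and put $\gamma_i=\kappa_{i-1}^{-1}\kappa_i\in K_{\alpha_i}$. Then $\gamma_1\cdots\gamma_k=1$. Suppose that \eqref{eq:chain} holds. Write each $\gamma_i$ as a word in $\alpha_i$. The concatenation of these words moves $1\in C_1$ to $\gamma_k\in C_k$ in the resulting chain. As $C_1\cap C_k=\varnothing$, this contradicts the fact that $K$ respects the chain. So for some $i$ we have $\gamma_i=\beta\beta'$, with $\beta\in K_{\alpha_{i-1}\cap\alpha_i}$ and $\beta'\in K_{\alpha_i\cap\alpha_{i+1}}$. Then $\kappa_{i-1}\beta=\kappa_i\beta'^{-1}$ lies in $Q_{i-1}\cap Q_i\cap Q_{i+1}$, as claimed.

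The case $k=3$ also shows that any pairwise intersecting family of such cosets has a common element. Indeed, two of them can be replaced by their intersection, which is again such a coset and meets all the others.

Now let $Y$ be a set of at most $\ell$ elements $(a,\kappa K(a))$, and join two of them if they lie in a common cell. The cells containing $(a,\kappa K(a))$ are indexed by the coset $\kappa K(a)$. By the claim, every cycle of length at least four in this graph has a chord. By the previous paragraph, every clique lies in a cell. The maximal cliques of a chordal graph are the bags of a tree decomposition \cite{Gav}, which proves \ref{U3}.
\end{proof}

\section{Application: Forbidden subgraphs}\label{sec:application}

Theorem~\ref{thm:main} lets us exclude many subgraphs at once, for example complete bipartite graphs $K_{s,t}$ with $s,t\ge3$. At the cost of one more exponential, a single host and a single colour serve for all graphs of a given order.

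\begin{theorem}
Let $n\ge1$, $r\ge2$, $\ell\ge3$ and $2\le g\le\ell$, and let $\cF$ be a family of $3$-connected graphs with at most $\ell$ vertices each. Call a graph \emph{admissible} if it has girth greater than $g$ and no subgraph in $\cF$. There is an admissible graph $G$, with at most $\tw_{19}(\poly(n,r,\ell))$ vertices, such that in every $r$-colouring of its edges some one colour contains an induced copy of every admissible $n$-vertex graph.
\end{theorem}

\begin{proof}
Let $F$ be the disjoint union of all admissible graphs on $[n]$. It is admissible and has at most $n2^{n^2}$ vertices. Take $G$ from Theorem~\ref{thm:main}; only its admissibility needs checking. If $G$ contains a member of $\cF$, then the vertices of that subgraph induce a $3$-connected graph, which is an atom. If $G$ has girth at most $g$, then a shortest cycle is an induced atom. In either case \ref{P2} places the atom in an $F$-forest. Each copy of $F$ in the forest meets its predecessors in a clique with at most two vertices, so by induction the atom lies in one copy. This contradicts the admissibility of $F$.
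\end{proof}

\end{document}
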